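\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\Rn}{\mathcal R_n}
\newcommand{\Wn}{\mathcal W_n}
\newcommand{\X}{\mathcal X}
\newcommand{\EE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Asymptotic Equivalence of Regression and White Noise is Governed by
Linear Widths, with Sharp Thresholds for Neural Network Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian white noise is the standard idealization of nonparametric regression.
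On the classical smoothness classes, the two models are asymptotically
equivalent in Le Cam's sense when the smoothness exceeds half the dimension.
This condition says both that the class has small metric entropy and that it is
well approximated by linear subspaces. This paper determines which of the two
properties matters. For local experiments with an arbitrary parameter set and
under mild regularity, we show that approximability by subspaces of dimension
$o(n)$ is sufficient for equivalence, and that approximability by subspaces of
dimension just above $n\log n$ is necessary. We derive a global criterion for
solid Fourier classes and exact thresholds for the function classes of shallow
neural networks. On the ReLU Barron class in $d$ variables, equivalence holds if
and only if $d\le2$. For $d\ge4$ the Le Cam distance tends to its largest
possible value under every design, even for networks with $d+2$ neurons. A
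counterpart of the negative results is proved for density estimation.
\end{abstract}

\section{Introduction}

Much of nonparametric theory is developed in the Gaussian white noise model and
then applied to regression data. The justification is asymptotic equivalence. If
the Le Cam distance between two experiments tends to zero, then every decision
problem with bounded loss has asymptotically the same attainable risks in both.
Equivalence was proved by Brown and Low (1996) for regression and by Nussbaum
(1996) for density estimation, and was extended by Brown et al.\ (2002, 2004),
Rohde (2004), Rei\ss{} (2008) and Ray and Schmidt-Hieber (2018). In the regression
results, the function has smoothness $s>d/2$, where $d$ is the number of
covariates. For $d=1$, Efromovich and Samarov (1996) and Brown and Zhang (1998)
showed that equivalence fails for rough classes, including at $s=1/2$.

The inequality $s>d/2$ has two readings. It says that the metric entropy is
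$O(\epsilon^{-q})$ for some $q<2$, so that the function can be estimated faster
than $n^{-1/4}$. It also says that $N$-dimensional linear spaces approximate the
class faster than $N^{-1/2}$. The existing proofs of equivalence use linear
approximation, while the counterexamples just cited violate both properties. They
therefore leave open whether linear approximation is necessary or is only a
device of the proofs. Neural networks make this question pressing. Barron classes
have the first property in every dimension and lose the second as the dimension
grows, and white noise is a customary model for classes of ridge functions
(Cand\`es, 2003).

In this paper, we show that linear approximation is necessary. Our first result
concerns local experiments, whose parameters lie within $O(n^{-1/2})$ of a given
function. Gaussian approximations of such experiments have been studied under
bounds on the dimension of the parameter set (Le Cam, 1985; Mammen, 1987). We
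treat arbitrary parameter sets and characterize equivalence by Kolmogorov widths,
up to a logarithmic factor in the dimension of the approximating spaces. We know
of no earlier necessary condition of this generality. It yields a global
criterion, again up to logarithms, for all solid Fourier classes with some positive
smoothness.

For Barron classes we obtain exact thresholds, boundary cases included. The
spectral Barron ball of order $s$ admits equivalence if and only if $s>d/2$. The
ball generated by the activation $t_+^k$ admits it if and only if $d\le2k$. Beyond
the boundary, the Le Cam distance tends to one for every design. This already
happens for networks with a fixed number of neurons, so even polynomial covering
numbers do not imply equivalence.

On a regular grid, such failures can be produced by a function that vanishes at
all design points. That argument is unavailable for good designs, from which
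Barron functions can be recovered faster than $n^{-1/2}$ (Voigtlaender, 2022). Our
argument compares the two likelihood processes instead. The regression likelihood
can be summarized in about $n\log n$ bits. The white noise likelihood over $N$
nearly orthogonal alternatives is nearly independent of any summary of $o(N)$
bits. Neither experiment can then imitate the other, although both may be equally
good at testing each single alternative.

Section~\ref{sec:classes} recalls the Barron classes, and Section~\ref{sec:exp}
defines the experiments. Section~\ref{sec:main} gives the general results.
Section~\ref{sec:barron} applies them to neural networks,
Section~\ref{sec:density} treats density estimation, and
Section~\ref{sec:conclusion} concludes. The proofs are collected in the Appendix.

\section{Barron classes and two measures of their size}\label{sec:classes}

Let $\X=[0,1]^d$, with $d$ fixed. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$
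for the norm and inner product of the real space $L^2(\X)$. The Kolmogorov width of
$\F\subset L^2(\X)$ is
\[
 w_N(\F):=\inf_{\dim V\le N}\ \sup_{f\in\F}\dist(f,V),
\]
where $V$ runs over linear subspaces. We consider two families of classes, each
with a radius $R>0$.
\begin{itemize}
\item (Spectral Barron class; Barron, 1993.) For $s>0$, $\mathcal B^s(R)$ consists
of the real functions $f(x)=\int e^{i\omega^\top x}\,d\nu(\omega)$ on $\X$, where
$\int(1+|\omega|)^s\,d|\nu|(\omega)\le R$.
\item (ReLU$^k$ class; Bach, 2017; E et al., 2022.) For an integer $k\ge1$,
$\mathcal V^k(R)$ consists of the functions
$f(x)=\int(\omega^\top x-b)_+^k\,d\nu(\omega,b)$, where $\nu$ is a signed measure
on $S^{d-1}\times[-\sqrt d,\sqrt d]$ of total variation at most $R$.
\end{itemize}
These classes are small in the sense of entropy and large in the sense of widths.
Siegel and Xu (2024) show that $\mathcal V^k(R)$ has $L^2$ metric entropy of order
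$\epsilon^{-2d/(d+2k+1)}$ and widths of order $N^{-(2k+1)/(2d)}$. The entropy
exponent is below $2$ for every $d$. Accordingly, the minimax rate for $k=1$ is
faster than $n^{-1/4}$ in every dimension (Parhi and Nowak, 2023). Our proofs do
not use these results.

\section{Experiments of interest and the Le Cam distance}\label{sec:exp}

In the regression experiment $\Rn$, with parameter $f\in\F$, we observe
\[
 (X_i,Y_i),\qquad Y_i=f(X_i)+\xi_i,\qquad i=1,\dots,n,
\]
where the $\xi_i$ are independent $N(0,1)$ variables. The \emph{design}
$(X_1,\dots,X_n)$ is independent of the errors and has a known law that does not
depend on $f$. It may be deterministic, and it may change with $n$. The
\emph{uniform design} consists of independent uniform points. In the white noise
experiment $\Wn$ we observe
\[
 W(g)=\sqrt n\,\langle f,g\rangle+Z(g),\qquad g\in L^2(\X),
\]
where $Z$ is an isonormal Gaussian process.

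We write $P_h$ and $Q_h$ for the laws of the data in $\Rn$ and $\Wn$ when
$f=h/\sqrt n$. The same symbols denote the corresponding expectations. Total
variation is normalized to lie in $[0,1]$. The deficiency of $\Rn$ with respect to
$\Wn$ is
\[
 \delta(\Rn,\Wn):=\inf_{\mathsf K}\ \sup_{h\in\sqrt n\F}
 \|\mathsf KP_h-Q_h\|_{\TV},
\]
where $\mathsf K$ runs over Markov kernels. The reverse deficiency is defined in
the same way, and the Le Cam distance $\Delta_n(\F)\in[0,1]$ is the larger of the
two. The experiments are asymptotically equivalent if $\Delta_n(\F)\to0$.

We use two standard facts. First, Gaussian laws with identity covariance whose
means are at distance $t$ are at total variation distance
\[
 \beta(t):=2\Phi(t/2)-1\le t/2 .
\]
Second, the minimax theorem for deficiencies (Le Cam, 1986; Torgersen, 1991) gives
\begin{equation}\label{eq:minimax}
 \delta(\Rn,\Wn)=\sup_\pi\ \inf_{\mathsf K}\int\|\mathsf KP_h-Q_h\|_{\TV}\,d\pi(h),
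\end{equation}
where $\pi$ runs over finitely supported priors. The same formula holds in the
reverse direction.

\section{Large sample comparison of the experiments}\label{sec:main}

\subsection{Local experiments with an arbitrary parameter set}

We first take $\F_n=f_{0,n}+\HH_n/\sqrt n$, where $f_{0,n}$ is known.

\begin{assumption}\label{as:local}
We have $0\in\HH_n$, and there is $b<\infty$ such that $\|h\|\le b$ for all $n$ and
all $h\in\HH_n$.
\end{assumption}

\begin{assumption}\label{as:partition}
There is a partition of $\X$ into $M_n$ measurable cells such that
$\sup_{h\in\HH_n}\|h-\bar h\|\to0$, where $\bar h$ is the cellwise average of $h$.
\end{assumption}

Assumption~\ref{as:local} is the usual localization. Assumption~\ref{as:partition}
holds with $M_n=n^{O(1)}$ whenever the differences $f-f_{0,n}$ are bounded in a
H\"older or $L^2$-Sobolev space of some positive order, however small.

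\begin{theorem}\label{thm:local}
Suppose that the design is uniform and that Assumption~\ref{as:local} holds.
\begin{enumerate}
\item[(i)] If $\|h\|_{L^4}\le b$ for all $h\in\HH_n$, then for every $N\ge1$,
\[
 \Delta_n(\F_n)^2\le b^2\sqrt{2N/n}+2\,w_N(\HH_n)^2 .
\]
In particular, equivalence holds if $w_{N_n}(\HH_n)\to0$ for some $N_n=o(n)$.
\item[(ii)] If Assumption~\ref{as:partition} holds and $\Delta_n(\F_n)\to0$, then
\[
 w_{N_n}(\HH_n)\to0\qquad\text{whenever}\qquad
 \frac{N_n}{n\log(2+M_n/n)}\to\infty .
\]
\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{app:local}. No convexity, symmetry or entropy
condition is imposed. Restricting the parameter set cannot increase the Le Cam
distance, so part (ii) applies to every local piece of a global class.

\begin{remark}
Assumption~\ref{as:partition} cannot be dropped. Let $h_1,h_2,\dots$ be independent
standard normal variables on the probability space $\X$, and let
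$\HH_n=\{0,h_1,h_2,\dots\}$. All its widths equal one. Under $P_0$, the variables
$Z_j=\sum_iY_ih_j(X_i)/(\sum_iY_i^2)^{1/2}$ are independent $N(0,1)$, and
$\sup_jP_0|dP_{h_j}/dP_0-e^{Z_j-1/2}|\to0$ by the law of large numbers. Such a
coupling of the likelihood processes implies equivalence (Le Cam, 1986).
\end{remark}

\subsection{Global experiments}

The next condition says that $\F$ contains many small, nearly orthogonal
perturbations of zero.

\begin{assumption}\label{as:flat}
There is $\kappa\ge1$ with the following property. For every large $N$ there are
$r_N>0$ and a probability measure $\pi_N$ on a compact subset of $C(\X)$, whose
elements satisfy $\|h\|=1$ and $th\in\F$ for $0\le t\le r_N$, such that
\begin{enumerate}
\item[(a)] $\int\langle h,g\rangle^2\,d\pi_N(h)\le\kappa\|g\|^2/N$ for all
$g\in L^2(\X)$;
\item[(b)] $\int h(x)^2\,d\pi_N(h)\le\kappa$ for all $x$, and
$\int\|h\|_{L^4}^4\,d\pi_N(h)\le\kappa\sqrt N$;
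\item[(c)] $\int\{h(x)-h(x')\}^2\,d\pi_N(h)\le\kappa N^{2/d}|x-x'|^2$ for all
$x,x'$.
\end{enumerate}
\end{assumption}

Under this condition the logarithm disappears and the design may be arbitrary.

\begin{theorem}\label{thm:flat}
Suppose that Assumption~\ref{as:flat} holds.
\begin{enumerate}
\item[(i)] If $\liminf\sqrt N\,r_N>0$, there is $c>0$ such that
$\liminf\delta(\Rn,\Wn)\ge c$ for every sequence of designs.
\item[(ii)] If $\sqrt N\,r_N\to\infty$, then $\delta(\Rn,\Wn)\to1$ for every
sequence of designs, and $\delta(\Wn,\Rn)\to1$ for the uniform design.
\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{app:flat}. For the positive direction we use
the following condition.

\begin{assumption}\label{as:sieve}
There are $\kappa<\infty$ and nested finite-dimensional spaces
$V_1\subset V_2\subset\cdots$ such that
\[
 \|g\|_\infty^2\le\kappa2^j\|g\|^2\quad(g\in V_j),\qquad
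 \sup_{f\in\F}\dist(f,V_j)\le\kappa2^{-j/2}j^{-2}.
\]
\end{assumption}

\begin{theorem}\label{thm:positive}
Under Assumption~\ref{as:sieve} and the uniform design, $\Delta_n(\F)\to0$.
\end{theorem}

Theorem~\ref{thm:positive} adapts the Gram--Schmidt construction that Rei\ss{}
(2008) used for periodic Sobolev balls, and we claim no novelty for the method.
Since we need it for nonperiodic classes, a proof is included in
Appendix~\ref{app:positive}.

Call a class $\F$ of real periodic functions \emph{solid} if it contains every real
$g$ whose Fourier coefficients satisfy $|\hat g|\le|\hat f|$ for some $f\in\F$. All
weighted $\ell_q$ bodies of Fourier coefficients are solid. For such classes the
widths alone decide the question, up to logarithms.

\begin{theorem}\label{thm:solid}
Let $\F$ be solid and bounded in a periodic $L^2$-Sobolev space of positive order,
and let the design be uniform. Then
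\[
 w_N(\F)=O\big(N^{-1/2}(\log N)^{-2}\big)\ \Longrightarrow\ \Delta_n(\F)\to0
 \ \Longrightarrow\ w_N(\F)=O\big(N^{-1/2}(\log N)^{1/2}\big).
\]
\end{theorem}

The proof is given in Appendix~\ref{app:solid}.

\section{Application to neural network classes}\label{sec:barron}

\begin{theorem}\label{thm:barron}
Let $R>0$. Let $\F=\mathcal B^s(R)$ with $s>0$, or let $\F=\mathcal V^k(R)$ and put
$s=k+1/2$.
\begin{enumerate}
\item[(i)] If $s>d/2$, then $\Delta_n(\F)\to0$ for the uniform design.
\item[(ii)] If $s=d/2$, then $\liminf\delta(\Rn,\Wn)>0$ for every sequence of
designs.
\item[(iii)] If $s<d/2$, then $\delta(\Rn,\Wn)\to1$ for every sequence of designs,
and $\delta(\Wn,\Rn)\to1$ for the uniform design.
\end{enumerate}
Parts (ii) and (iii) remain true if $\mathcal B^s(R)$ is reduced to its elements of
the form $a\cos(\omega^\top x)$, or if $\mathcal V^k(R)$ is reduced to networks with
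at most $k+d+1$ neurons.
\end{theorem}

The proof is given in Appendix~\ref{app:barron}. Equivalence thus holds for
Barron's original class ($s=1$) only when $d=1$, and for the ReLU class only when
$d\le2$.

\begin{remark}
The networks in $\mathcal V^1(R)$ with at most $d+2$ neurons form a Lipschitz image
of a compact finite-dimensional set. Their covering numbers in the supremum norm are
polynomial in $1/\epsilon$. For $d\ge4$ and the uniform design, both deficiencies
nevertheless tend to one. This does not prevent particular risks, such as the
minimax rate in $L^2$, from agreeing in the two models. It shows that such agreement
cannot be deduced from equivalence.
\end{remark}

\section{Extension to density estimation}\label{sec:density}

Let $0<R<1$, and let $f$ range over the elements of $\mathcal B^s(R)$ with integral
zero. Let $\mathcal D_n$ consist of $n$ independent observations from the density
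$1+f$. Its Gaussian counterpart $\Wn'$ is the white noise experiment with drift
$2\sqrt{1+f}$.

\begin{theorem}\label{thm:density}
If $s=d/2$, then $\liminf\delta(\mathcal D_n,\Wn')>0$. If $s<d/2$, then
$\delta(\mathcal D_n,\Wn')\to1$.
\end{theorem}

The proof is given in Appendix~\ref{app:density}. For $d=1$ the threshold is exact,
because Nussbaum (1996) proved equivalence on H\"older balls of order above $1/2$
whose densities are bounded away from zero.

\section{Conclusion}\label{sec:conclusion}

We have shown that the validity of the white noise approximation is controlled by
linear widths and that small metric entropy does not suffice. Barron classes avoid
the curse of dimensionality in estimation but are subject to it in asymptotic
equivalence, with the exact thresholds of Theorem~\ref{thm:barron}. Three points
are not settled here. Theorems~\ref{thm:local} and~\ref{thm:solid} leave
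logarithmic gaps. For global classes that are not solid, our necessary condition
concerns the widths of their local pieces only. Finally, we have not proved the
positive counterpart of Theorem~\ref{thm:density} for $d\ge2$.

\appendix
\section*{Appendix}

\section{Key lemmas}\label{app:lemmas}

Put $\|g\|_n^2=n^{-1}\sum_ig(X_i)^2$, with inner product
$\langle\cdot,\cdot\rangle_n$. Throughout this section, $\pi$ is a finitely supported
prior, and $\EE$ denotes expectation when $h\sim\pi$ and, independently, the
regression data have law $P_0$. For $\tau>0$, define
\[
 L_h:=\frac{dP_{\tau h}}{dP_0}=e^{\tau u_h},\qquad
 u_h:=\frac1{\sqrt n}\sum_{i=1}^nY_ih(X_i)-\frac\tau2\|h\|_n^2,\qquad
 U_h:=\frac{L_h-1}{\tau}.
\]
The first lemma compresses the regression likelihood.

\begin{lemma}\label{lem:compress}
For all $\kappa,\tau_0\ge1$ and $\eta>0$ there are positive constants $\rho,B,C$ with
the following property. Let $0<\tau\le\tau_0$. Fix a partition of $\X$ into $M$
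cells and, for each $h\in\supp\pi$, a cellwise constant function $\bar h$. Suppose
that
\[
 \EE\|h\|_n^2\le\kappa,\qquad \EE\|h-\bar h\|_n^2\le\rho^2 .
\]
Then there are a finite set $\G$ of functions $g:\supp\pi\to[-B,B]$ with
$1+\tau g\ge0$, and a statistic $\hat g$ with values in $\G$, such that
\[
 \log|\G|\le Cn\log(2+M/n),\qquad \EE|U_h-\hat g(h)|\le\eta .
\]
\end{lemma}

\begin{proof}
Given $h$ and the design, $\log L_h\sim N(-\sigma^2/2,\sigma^2)$ with
$\sigma=\tau\|h\|_n$. The conditional expectations of $|U_h|$ and $U_h^2$ are
therefore at most $\|h\|_n$ and $\|h\|_n^2e^{\sigma^2}$. Let $\chi(u)$ be
$(e^{\tau u}-1)/\tau$ clipped to $[-B,B]$. Splitting according to whether
$\|h\|_n>t$ gives
\[
 \EE|U_h-\chi(u_h)|\le\kappa/t+\kappa e^{\tau_0^2t^2}/B .
\]
Choose $t$ and then $B$ so that this is at most $\eta/3$. The function $\chi$ is
$(1+\tau_0B)$-Lipschitz and satisfies $1+\tau\chi\ge0$.

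Round $Y_i$ toward zero to a multiple $\bar Y_i$ of $\rho$. Define $\bar u_h$ like
$u_h$, with $\bar Y_i$ and $\bar h$ in place of $Y_i$ and $h$. Given $h$ and the
design, the variables
\[
 Y_ih(X_i)-\bar Y_i\bar h(X_i)=(Y_i-\bar Y_i)h(X_i)+\bar Y_i(h-\bar h)(X_i)
\]
are independent and centered. Hence, by the Cauchy--Schwarz inequality,
\[
 \EE|u_h-\bar u_h|\le\rho(\sqrt\kappa+1)+\tau_0\rho(2\sqrt\kappa+\rho)/2 .
\]
Choose $\rho$ so that $\EE|\chi(u_h)-\chi(\bar u_h)|\le\eta/3$.

Let $A=3B/\eta$. Put $\hat g(h)=\chi(\bar u_h)$ if $\sum_i|Y_i|\le An$, and
$\hat g=0$ otherwise. The second case has probability at most $1/A$, so it adds at
most $\eta/3$ to the error. In the first case, $\hat g$ is determined by the cell
counts and by the list of the integers $\bar Y_i/\rho$, ordered by cell. There are at
most $\binom{M+n}{n}\le\{e(1+M/n)\}^n$ vectors of counts and at most
$\{2e(1+A/\rho)\}^n$ lists. This gives the bound on $|\G|$.
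\end{proof}

The next two lemmas show that a short summary has little correlation with white
noise. Let $v_h\in L^2(\X)$, $h\in\supp\pi$, satisfy
\begin{equation}\label{eq:flat}
 \int\langle v_h,g\rangle^2\,d\pi(h)\le\|g\|^2/N\qquad\text{for all }g\in L^2(\X).
\end{equation}

\begin{lemma}\label{lem:gauss}
Assume \eqref{eq:flat}. Let $\psi_h$ be $\ell$-Lipschitz functions with
$E\psi_h(Z(v_h))=0$, and let $\G$ be a finite set of functions
$\supp\pi\to[-B,B]$. Then $\Xi=\max_{g\in\G}\int g(h)\psi_h(Z(v_h))\,d\pi(h)$
satisfies, for $t>0$,
\[
 \Pr(\Xi>t)\le|\G|\exp\Big(-\frac{Nt^2}{2B^2\ell^2}\Big),\qquad
 E\,\Xi\le B\ell\sqrt{2\log|\G|/N}.
\]
\end{lemma}

\begin{proof}
For fixed $g$, the integral is a centered function of a standard Gaussian vector in
the span of the $v_h$. Shifting that vector by $z$ changes the integral by at most
$B\ell\int|\langle v_h,z\rangle|\,d\pi\le B\ell\|z\|/\sqrt N$. By Gaussian
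concentration (Boucheron et al., 2013, Theorem 5.5), the integral is sub-Gaussian
with variance factor $B^2\ell^2/N$. Both bounds follow.
\end{proof}

\begin{lemma}\label{lem:list}
Let $\|h\|\le b$ on $\supp\pi$. Let $\Pi$ be an orthogonal projection such that
$v_h=h-\Pi h$ satisfies \eqref{eq:flat}. Let $T$ be a randomized statistic in $\Wn$
with values in a finite set $\mathcal T$ of functions $\supp\pi\to\{0,1\}$. Then, for
every $D\ge1$,
\[
 \int\{Q_h[T(h)]-Q_0[T(h)]\}\,d\pi
 \le\int\beta(\|\Pi h\|)\,d\pi+\frac{4e^{b^2}}D+D^2\sqrt{2\log|\mathcal T|/N}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda_g=\exp\{Z(g)-\|g\|^2/2\}$. The left side equals
$\int Q_0[(\Lambda_h-1)T(h)]\,d\pi$, and
\[
 \Lambda_h-1=(\Lambda_{\Pi h}-1)+\Lambda_{\Pi h}(\Lambda_{v_h}-1).
\]
The first term contributes at most $\int Q_0(\Lambda_{\Pi h}-1)_+\,d\pi
=\int\beta(\|\Pi h\|)\,d\pi$.

Write $\psi_h(Z(v_h))$ for $\min(\Lambda_{v_h},D)$ minus its mean. The function
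$\psi_h$ is $D$-Lipschitz. The families $\{Z(\Pi h)\}$ and $\{Z(v_h)\}$ are
independent, and $Q_0(\Lambda_g-D)_+\le e^{b^2}/D$ for $\|g\|\le b$. Thus the second
term differs from $\min(\Lambda_{\Pi h},D)\,\psi_h(Z(v_h))$ by at most $4e^{b^2}/D$
in $L^1(Q_0)$. Condition on $\{Z(\Pi h)\}$, and apply Lemma~\ref{lem:gauss} to the
functions $h\mapsto\min(\Lambda_{\Pi h},D)\,t(h)$, $t\in\mathcal T$.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{app:local}

Subtracting $f_{0,n}$ from the observations, we may take $f_{0,n}=0$.

\paragraph{Part (i).}
Let $\pi$ put mass $\pi_j>0$ on $h_j$, $j=1,\dots,m$. Define the $m\times m$ matrices
\[
 G_{jl}=\sqrt{\pi_j\pi_l}\,\langle h_j,h_l\rangle,\qquad
 \hat G_{jl}=\sqrt{\pi_j\pi_l}\,\langle h_j,h_l\rangle_n .
\]
A Gaussian shift experiment is determined up to equivalence by the Gram matrix of
its means. On $\supp\pi$, therefore, $\Wn$ is equivalent to
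$\{N(\pi_j^{-1/2}G^{1/2}e_j,I_m)\}_j$. Given the design, $\Rn$ is equivalent to the
same family with $\hat G$ in place of $G$. The design can be simulated or discarded.
Hence, in both directions, the infimum in \eqref{eq:minimax} is at most
\[
 E\sum_j\pi_j^{1/2}\,|(G^{1/2}-\hat G^{1/2})e_j|
 \le E\|G^{1/2}-\hat G^{1/2}\|_{\HS}\le\big(E\|G-\hat G\|_{1}\big)^{1/2}.
\]
Here $\|\cdot\|_1$ is the trace norm, and the last step is the inequality
$\|G^{1/2}-\hat G^{1/2}\|_{\HS}^2\le\|G-\hat G\|_1$ of Powers and St\o rmer (1970).

We have $E\hat G=G$ and
$E\|\hat G-G\|_{\HS}^2\le n^{-1}\int(\sum_j\pi_jh_j^2)^2\,dx\le b^4/n$. Let $\Gamma$
project onto the orthogonal complement of the $N$ leading eigenvectors of $G$. The
nonzero eigenvalues of $G$ are those of $\int h\otimes h\,d\pi$, so
\[
 \tr(\Gamma G)=\inf_{\dim V\le N}\int\dist(h,V)^2\,d\pi\le w_N(\HH_n)^2 .
\]
Thus $E\|\Gamma(G-\hat G)\Gamma\|_1\le2w_N(\HH_n)^2$. The rest of $G-\hat G$ has rank
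at most $2N$ and Hilbert--Schmidt norm at most $\|G-\hat G\|_{\HS}$. Its expected
trace norm is at most $b^2\sqrt{2N/n}$. This proves (i).

\paragraph{Part (ii).}
Suppose that $w_{N_n}(\HH_n)>c>0$ along a subsequence, and put
$N=\lfloor N_n/2\rfloor$. We first convert the width into a prior, using the classical
relation between widths and eigenvalues (Ismagilov, 1968).

The set $\mathcal A=\{A:0\le A\le I,\ \tr A\le N\}$ of operators on $L^2(\X)$ is convex
and compact in the weak operator topology. For $A\in\mathcal A$, the eigenvectors with
eigenvalue above $1/2$ span a space of dimension at most $2N$. Hence some $h\in\HH_n$
satisfies $\langle h,(I-A)h\rangle>c^2/2$. By the minimax theorem of Fan (1953), there
is a finitely supported $\pi$ on $\HH_n$ with
$\int\langle h,(I-A)h\rangle\,d\pi\ge c^2/3$ for all $A\in\mathcal A$. Let $\Pi$
project onto the $N$ leading eigenvectors of $\int h\otimes h\,d\pi$, and put
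$v_h=h-\Pi h$. Then $\int\|v_h\|^2d\pi\ge c^2/3$, and \eqref{eq:flat} holds with
$N/b^2$ in place of $N$. Since $\beta$ is concave on $[0,\infty)$ and
$\|h\|-\|\Pi h\|\ge\|v_h\|^2/(2b)$,
\begin{equation}\label{eq:gap}
 \int\{\beta(\|h\|)-\beta(\|\Pi h\|)\}\,d\pi\ge\frac{\beta'(b)c^2}{6b}>0 .
\end{equation}

Fix $\eta>0$. For large $n$, Lemma~\ref{lem:compress} applies with $\tau=\tau_0=1$ and
$M=M_n$, and it gives $\log|\G|=o(N)$. Put $T(h)=\ind\{\hat g(h)>0\}$. Since
$(U_h)_+-U_hT(h)\le|U_h-\hat g(h)|$,
\[
 \int\|P_h-P_0\|_{\TV}\,d\pi=\EE(U_h)_+\le\int\{P_h[T(h)]-P_0[T(h)]\}\,d\pi+\eta .
\]
Because $\delta(\Rn,\Wn)\to0$, the left side is at least
$\int\beta(\|h\|)\,d\pi-o(1)$. Because $\delta(\Wn,\Rn)\to0$, we can replace $T$ by a
randomized statistic in $\Wn$ with the same finite range, changing the right side by
$o(1)$. Lemma~\ref{lem:list} then yields
\[
 \int\{\beta(\|h\|)-\beta(\|\Pi h\|)\}\,d\pi\le\eta+4e^{b^2}/D+o(1)
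\]
for each fixed $D$. For small $\eta$ and large $D$, this contradicts \eqref{eq:gap}.
\qed

\section{Proof of Theorem \ref{thm:flat}}\label{app:flat}

\paragraph{Step 1: choice of the prior.}
Fix $\tau_0\ge1$ and $\eta,\gamma>0$, and put $\kappa'=2\kappa$. Take $\rho,B,C$ from
Lemma~\ref{lem:compress} for $(\kappa',\tau_0,\eta)$. Let $N=\lambda n$, with an
integer $\lambda$ to be chosen. Partition $\X$ into $M\le C_1N$ cubes of diameter at
most $\rho/(2\sqrt\kappa N^{1/d})$, where $C_1=C_1(\kappa,d,\rho)$. Let $\bar h$ take
on each cube the value of $h$ at its center. By (c),
$\int(h-\bar h)(x)^2\,d\pi_N\le\rho^2/4$ for all $x$.

Round each $h$ to a sufficiently fine finite net of the support of $\pi_N$. This gives
a finitely supported prior $\pi$ that satisfies (a) and (b) with $\kappa'$, and
$\int(h-\bar h)(x)^2\,d\pi\le\rho^2$ for all $x$. Lemma~\ref{lem:compress} now applies
to every design and every $\tau\le\tau_0$. Choose $\lambda$ so large that
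\begin{equation}\label{eq:size}
 \log|\G|\le Cn\log(2+C_1\lambda)\le\gamma N .
\end{equation}
It is essential that $\lambda$ does not depend on $\tau$. In Steps 2 and 3,
$\tau\in(0,\tau_0]$ is any fixed number with $\tau/\sqrt n\le r_N$ for all large $n$.
Then $0$ and $\tau h/\sqrt n$, $h\in\supp\pi$, belong to $\F$.

\paragraph{Step 2: regression cannot simulate white noise.}
Let $\psi(z)=\Phi(z-\tau/2)-\Phi(-\tau/\sqrt8)$. This function is $1$-Lipschitz, and
its range is an interval of length one that contains zero. Since $\|h\|=1$,
\[
 Q_0[\psi(W(h))]=0,\qquad Q_{\tau h}[\psi(W(h))]=\beta(\tau/\sqrt2).
\]
In the sample space of $\Wn$, consider the event
\[
 \Omega=\Big\{\int\psi(W(h))\,d\pi\le\eta\tau,\quad
 \max_{g\in\G}\int g(h)\psi(W(h))\,d\pi\le\eta\Big\}.
\]
Take $\gamma<\eta^2/(2\kappa'B^2)$. By (a), \eqref{eq:size} and
Lemma~\ref{lem:gauss}, $Q_0(\Omega^c)\to0$. By the Cauchy--Schwarz inequality,
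$Q_{\tau h}(\Omega^c)\le e^{\tau^2/2}Q_0(\Omega^c)^{1/2}\to0$, uniformly in $h$. Thus
\[
 \int Q_{\tau h}[\psi(W(h))\ind_\Omega]\,d\pi\to\beta(\tau/\sqrt2).
\]
Now let $W$ be generated from the regression data by an arbitrary kernel $\mathsf K$,
and include this randomization in $\EE$. By Lemma~\ref{lem:compress} and the
definition of $\Omega$,
\begin{align*}
 \int(\mathsf KP_{\tau h})[\psi(W(h))\ind_\Omega]\,d\pi
 &=\EE[L_h\,\psi(W(h))\ind_\Omega]\\
 &\le\EE[\{1+\tau\hat g(h)\}\psi(W(h))\ind_\Omega]+\eta\tau\le3\eta\tau .
\end{align*}
Comparing the two displays, we obtain for every sequence of designs
\begin{equation}\label{eq:RW}
 \liminf\delta(\Rn,\Wn)\ge\beta(\tau/\sqrt2)-3\eta\tau .
\end{equation}

For (i), take $\tau_0=1$ and $\eta=1/20$, which fixes $\lambda$. Then
$\tau=\min\{1,\frac12\lambda^{-1/2}\liminf\sqrt Nr_N\}$ is admissible. By concavity,
$\beta(\tau/\sqrt2)\ge\tau\beta(1/\sqrt2)>\tau/4$, so the right side of
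\eqref{eq:RW} exceeds $\tau/10$. Under the hypothesis of (ii), $\tau=\tau_0$ is always
admissible. Letting $\eta\to0$ and then $\tau\to\infty$ proves the first claim of
(ii).

\paragraph{Step 3: white noise cannot simulate regression.}
Let the design be uniform, and take $\tau=\tau_0$. By (a) and (b),
\[
 \EE(\|h\|_n^2-1)^2\le\frac{\kappa'\sqrt N}{n}\to0,\qquad
 \iint E\langle h,h'\rangle_n^2\,d\pi\,d\pi\le\frac{\kappa'}N+\frac{\kappa'^2}n\to0 .
\]
We claim that $\bar L:=\int L_h\,d\pi\to1$ in $L^1(P_0)$. Indeed,
$\bar L':=\int L_h\ind\{\|h\|_n^2\le2\}\,d\pi$ has mean tending to one. Its second
moment is at most $\iint E\exp\{\tau^2\min(\langle h,h'\rangle_n,2)\}\,d\pi\,d\pi$,
which tends to one. So $\bar L'\to1$ in $L^2$, while $\bar L-\bar L'\ge0$ has mean
tending to zero.

Put $\hat L_h=1+\tau\hat g(h)\ge0$ and
$T(h)=\ind\{\hat L_h>\tau,\ \int\hat L_{h'}\,d\pi(h')\le2\}$. The statistic $T$ takes at
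most $|\G|$ values, and $\int T\,d\pi\le2/\tau$ always. We have
$\EE|L_h-\hat L_h|\le\eta\tau$ and
$\EE L_h^{1/2}=\EE e^{-\tau^2\|h\|_n^2/8}\to e^{-\tau^2/8}$. Moreover,
\begin{align*}
 L_h\ind\{\hat L_h\le\tau\}&\le(2\tau L_h)^{1/2}+2|L_h-\hat L_h|,\\
 \bar L\,\ind\Big\{\int\hat L_h\,d\pi>2\Big\}&\le2|\bar L-1|+\int|L_h-\hat L_h|\,d\pi .
\end{align*}
It follows that
\[
 \liminf\int P_{\tau h}[T(h)]\,d\pi\ge1-\sqrt{2\tau}\,e^{-\tau^2/8}-3\eta\tau .
\]
Now compose $T$ with any kernel from $\Wn$ to $\Rn$, and call the result $T'$. Apply
Lemma~\ref{lem:list} to the law of $\tau h$, with $\Pi=0$ and with $N/(\kappa'\tau^2)$
in place of $N$. By \eqref{eq:size},
\[
 \int Q_{\tau h}[T'(h)]\,d\pi\le\frac2\tau+\frac{4e^{\tau^2}}D+D^2\tau\sqrt{2\kappa'\gamma}.
\]
The difference of the last two bounds is a lower bound for
$\liminf\delta(\Wn,\Rn)$. Let $\gamma\to0$, $D\to\infty$, $\eta\to0$ and
$\tau\to\infty$, in this order. \qed

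\section{Proof of Theorem \ref{thm:positive}}\label{app:positive}

Let $\Pi_j$ be the projection onto $V_j$, and put $f_j=\Pi_jf$. Choose $m$ and $J$ with
$2^m\asymp n^{1/4}$ and $2^J\asymp n/\log^2n$. Replacing $f$ by $f_J$ changes the law in
either experiment by at most $\sqrt n\|f-f_J\|=O(1/\log n)$ in total variation.

Define $A:V_J\to\mathbb R^n$ by $Ag=n^{-1/2}(g(X_i))_{i\le n}$, and let $H=A^*A-I$. The
squares of an orthonormal basis of $V_j$ sum to at most $\kappa2^j$ at every point. In
particular, $\dim V_j\le\kappa2^j$, and
\begin{equation}\label{eq:H}
 E\|\Pi_jHg\|^2\le\kappa2^j\|g\|^2/n\quad(g\in V_j),\qquad
 E\|\Pi_mH\Pi_m\|_{\HS}^2\le\kappa^24^m/n\to0 .
\end{equation}
By the matrix Chernoff inequality (Tropp, 2012, Theorem 1.1), the event
$\|H\|\le1/2$ fails with probability at most $2\kappa2^J\exp\{-cn/(\kappa2^J)\}\to0$.
We work on this event.

Define $U:V_J\to\mathbb R^n$ as follows. On $V_m$, put $U=A$. For $m<j\le J$, let $R_j$
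project onto $AV_{j-1}$, and let $B_j$ be the restriction of $(I-R_j)A$ to
$D_j=V_j\ominus V_{j-1}$. On $D_j$, put $U=B_j(B_j^*B_j)^{-1/2}$. Then $U$ maps $D_j$
isometrically onto $AV_j\ominus AV_{j-1}$, so $U^*U=I+\Pi_mH\Pi_m$.

For $g\in D_j$ and $g'\in V_{j-1}$, we have $(Ag)^\top Ag'=\langle Hg,g'\rangle$ and
$|Ag'|\ge\|g'\|/\sqrt2$. Hence $|R_jAg|\le\sqrt2\|\Pi_jHg\|$. Also
\[
 |B_jg-Ug|\le\|(B_j^*B_j-I)g\|\le\|\Pi_jHg\|+\|A\|\,|R_jAg| .
\]
Thus $|(A-U)g|\le5\|\Pi_jHg\|$. By \eqref{eq:H}, uniformly over $\F$,
\[
 E\big[\sqrt n\,|(A-U)f_J|\,\ind\{\|H\|\le1/2\}\big]
 \le C\sum_{j>m}2^{j/2}\|f_j-f_{j-1}\|=O(1/m)\to0 .
\]
We may therefore replace the mean $\sqrt nAf_J$ of the responses by $\sqrt nUf_J$. Given
the design, the resulting experiment is equivalent to observing
$N(\sqrt nf_J,(U^*U)^{-1})$ in $V_J$. By Pinsker's inequality, this law is within
$C\|\Pi_mH\Pi_m\|_{\HS}$ of $N(\sqrt nf_J,I)$ in total variation. The latter is the law
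of a sufficient statistic in the white noise experiment with drift $f_J$. The second
bound in \eqref{eq:H} completes the proof. \qed

\section{Proof of Theorem \ref{thm:solid}}\label{app:solid}

Let $e_l(x)=e^{2\pi il^\top x}$ for $l\in\mathbb Z^d$. For a finite-dimensional real
subspace $V$, let $\Pi_V$ project onto its complexification, and put
$\Lambda(V)=\{l:\|\Pi_Ve_l\|^2>1/2\}$. This set is symmetric and has at most $2\dim V$
elements. Averaging over translations gives
\begin{equation}\label{eq:average}
 \int_\X\dist(f(\cdot+t),V)^2\,dt=\sum_l|\hat f(l)|^2(1-\|\Pi_Ve_l\|^2)
 \ge\frac12\sum_{l\notin\Lambda(V)}|\hat f(l)|^2 .
\end{equation}
A solid class is translation invariant.

For the first implication, apply \eqref{eq:average} to subspaces of dimension $2^j$ with
error $O(2^{-j/2}j^{-2})$. Let $V_j$ consist of the real trigonometric polynomials with
frequencies in the union of the first $j$ resulting sets. Then
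Assumption~\ref{as:sieve} holds, and Theorem~\ref{thm:positive} applies.

For the second implication, write $w_N=w_N(\F)$, which tends to zero by compactness.
Suppose that $Nw_N^2/\log N\to\infty$ along a subsequence. Put $n=\lceil4/w_N^2\rceil$,
so that $n\to\infty$ and $N/(n\log n)\to\infty$. Let
$\HH_n=\{h\in\sqrt n\F:\|h\|\le1\}$. It satisfies Assumptions~\ref{as:local}
and~\ref{as:partition} with $M_n=n^{O(1)}$. If $\dim V\le N/2$, then
$|\Lambda(V)|\le N$, so some $f\in\F$ has
$\sum_{l\notin\Lambda(V)}|\hat f(l)|^2\ge w_N^2/4\ge1/n$. By solidity, $\HH_n$ contains a
unit vector with no frequencies in $\Lambda(V)$, together with all its translates. By
\eqref{eq:average}, $w_{\lfloor N/2\rfloor}(\HH_n)\ge1/\sqrt2$.
Theorem~\ref{thm:local}(ii), applied along the subsequence, excludes equivalence. \qed

\section{Proof of Theorem \ref{thm:barron}}\label{app:barron}

\paragraph{Part (i).}
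Let $V_j$ consist of the piecewise polynomials of degree at most $\lfloor s\rfloor$ on the
dyadic cubes of side $\ell=2^{-\lfloor j/d\rfloor}$. Then
$\|g\|_\infty^2\le C2^j\|g\|^2$ on $V_j$.

Approximate $e^{i\omega^\top x}$ by its Taylor polynomials if $|\omega|\ell\le1$, and by
zero otherwise. In both cases the error is at most $C(|\omega|\ell)^s$. The neuron
$(\omega^\top x-b)_+^k$ is a polynomial on every cube that misses the hyperplane
$\omega^\top x=b$. The other cubes have total volume $O(\ell)$, and the neuron is
$O(\ell^k)$ on them. Its distance to $V_j$ is therefore $O(\ell^{k+1/2})$.

By Minkowski's inequality, both classes satisfy $\dist(f,V_j)\le C2^{-js/d}$. For $s>d/2$,
Theorem~\ref{thm:positive} applies.

\paragraph{Parts (ii) and (iii).}
By Theorem~\ref{thm:flat}, it suffices to verify Assumption~\ref{as:flat} with
$r_N=cN^{-s/d}$ when $s\le d/2$. Let $K=\lceil N^{1/d}\rceil$.

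For $\mathcal B^s(R)$, let $\pi_N$ be uniform on the orthonormal functions
\begin{equation}\label{eq:cos}
 h(x)=\sqrt2\cos(2\pi l^\top x),\qquad l\in\{1,\dots,K\}^d .
\end{equation}
They are bounded by $\sqrt2$, have Lipschitz constant $O(K)$, and belong to
$\mathcal B^s(CK^s)$. Conditions (a)--(c) follow.

For $\mathcal V^k(R)$ we have $d\ge3$. We use thin ridge functions, as in the entropy lower
bounds of Siegel and Xu (2024). Put $q=k+d$, and take the $q$th difference of the
activation,
\[
 \varphi(t)=\sum_{j=0}^q(-1)^j\binom qj(t-j)_+^k .
\]
This is a nonzero Lipschitz function supported in $[0,q]$. Its Fourier transform satisfies
\begin{equation}\label{eq:phi}
 |\hat\varphi(t)|=k!\,|2\sin(t/2)|^q\,|t|^{-k-1}\le C|t|^{(d-1)/2}.
\end{equation}
Let $x_0$ be the center of $\X$, and suppose that $K\ge8q$. Draw $\omega$ uniformly from
$S^{d-1}$ and, independently, $b$ uniformly from $[-1/8,1/8]$. Define
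\[
 g_{\omega,b}(x)=\sqrt K\,\varphi\big(K\{\omega^\top(x-x_0)-b\}\big).
\]
The hyperplane sections of $\X$ within distance $1/4$ of $x_0$ have volumes between two
positive constants. Hence $\|g_{\omega,b}\|\asymp1$ and
$\|g_{\omega,b}\|_{L^4}^4\le CK\le C\sqrt N$.

Let $\pi_N$ be the law of $h=g_{\omega,b}/\|g_{\omega,b}\|$. Each $h$ is a network with
$q+1$ neurons, with biases in $[-\sqrt d,\sqrt d]$ and with coefficients whose absolute
values sum to at most $CK^{k+1/2}$. This gives $r_N=cN^{-s/d}$. Integrating over $b$,
\[
 \int_{\mathbb R}g_{\omega,b}(x)^2\,db=\|\varphi\|_{L^2(\mathbb R)}^2,\qquad
 \int_{\mathbb R}\{g_{\omega,b}(x)-g_{\omega,b}(x')\}^2\,db
 \le K^2|x-x'|^2\|\varphi'\|_{L^2(\mathbb R)}^2 .
\]
This proves (b) and (c). For (a), extend $v\in L^2(\X)$ by zero to $\mathbb R^d$.
Plancherel's theorem in $b$ and \eqref{eq:phi} give
\[
 \int_{\mathbb R}\langle g_{\omega,b},v\rangle^2\,db
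 =\frac1{2\pi K}\int_{\mathbb R}|\hat\varphi(t/K)|^2|\hat v(t\omega)|^2\,dt
 \le\frac C{K^d}\int_{\mathbb R}|\hat v(t\omega)|^2|t|^{d-1}\,dt .
\]
By polar coordinates, the average of the right side over $\omega$ is at most
$C\|v\|^2/N$. Only single cosines and networks with $k+d+1$ neurons were used, which proves
the last assertion of the theorem. \qed

\section{Proof of Theorem \ref{thm:density}}\label{app:density}

We repeat Steps 1 and 2 of Appendix~\ref{app:flat} with the prior \eqref{eq:cos}, whose
elements have integral zero. For $f=\tau h/\sqrt n$, the drift in $\Wn'$ is
$2+\tau h/\sqrt n+O(1/n)$, uniformly on $\X$. After subtraction of the constant, the law of
the data is within $O(n^{-1/2})$ of $Q_{\tau h}$ in total variation. It remains to establish
the conclusion of Lemma~\ref{lem:compress}, for fixed $\tau\le\tau_0$ and all large $n$, with
\[
 L_h=\prod_{i=1}^n\{1+\tau h(X_i)/\sqrt n\}
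\]
and independent uniform $X_i$.

We have $\EE U_h^2=\{(1+\tau^2/n)^n-1\}/\tau^2\le e^{\tau_0^2}$. So clipping $U_h$ at a level
$B=B(\tau_0,\eta)$ costs at most $\eta/3$. Since $|h|\le\sqrt2$, Taylor's formula gives
\[
 \EE\Big|\frac{\log L_h}\tau-\frac1{\sqrt n}\sum_{i=1}^nh(X_i)+\frac\tau2\Big|\to0 .
\]
Take $\bar h$ to be the cellwise average of $h$ over $M\le C_1N$ cubes, chosen so that
$\|h-\bar h\|\le\rho$. The function $h-\bar h$ has integral zero, so replacing $h$ by $\bar h$
in the sum costs at most $\rho$. For small $\rho=\rho(\tau_0,\eta)$ and large $n$, the
statistic
\[
 \hat g(h)=\chi\Big(n^{-1/2}\sum_i\bar h(X_i)-\tau/2\Big)
\]
therefore satisfies $\EE|U_h-\hat g(h)|\le\eta$. It depends only on the cell counts, so it
takes at most $\binom{M+n}n$ values. Thus \eqref{eq:RW} holds for
$\delta(\mathcal D_n,\Wn')$, and both claims follow as before. \qed

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

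Bach, F. (2017): ``Breaking the curse of dimensionality with convex neural networks,''
\emph{Journal of Machine Learning Research}, 18(19), 1--53.

Barron, A.~R. (1993): ``Universal approximation bounds for superpositions of a sigmoidal
function,'' \emph{IEEE Transactions on Information Theory}, 39, 930--945.

Boucheron, S., G. Lugosi, and P. Massart (2013): \emph{Concentration Inequalities}. Oxford
University Press.

Brown, L.~D., T.~T. Cai, M.~G. Low, and C.-H. Zhang (2002): ``Asymptotic equivalence theory for
nonparametric regression with random design,'' \emph{Annals of Statistics}, 30, 688--707.

Brown, L.~D., A.~V. Carter, M.~G. Low, and C.-H. Zhang (2004): ``Equivalence theory for density
estimation, Poisson processes and Gaussian white noise with drift,'' \emph{Annals of
Statistics}, 32, 2074--2097.

Brown, L.~D., and M.~G. Low (1996): ``Asymptotic equivalence of nonparametric regression and
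white noise,'' \emph{Annals of Statistics}, 24, 2384--2398.

Brown, L.~D., and C.-H. Zhang (1998): ``Asymptotic nonequivalence of nonparametric experiments
when the smoothness index is 1/2,'' \emph{Annals of Statistics}, 26, 279--287.

Cand\`es, E.~J. (2003): ``Ridgelets: estimating with ridge functions,'' \emph{Annals of
Statistics}, 31, 1561--1599.

E, W., C. Ma, and L. Wu (2022): ``The Barron space and the flow-induced function spaces for
neural network models,'' \emph{Constructive Approximation}, 55, 369--406.

Efromovich, S., and A. Samarov (1996): ``Asymptotic equivalence of nonparametric regression and
white noise model has its limits,'' \emph{Statistics and Probability Letters}, 28, 143--145.

Fan, K. (1953): ``Minimax theorems,'' \emph{Proceedings of the National Academy of Sciences},
39, 42--47.

Ismagilov, R.~S. (1968): ``On $n$-dimensional diameters of compacts in a Hilbert space,''
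\emph{Functional Analysis and Its Applications}, 2, 125--132.

Le Cam, L. (1985): ``Sur l'approximation de familles de mesures par des familles gaussiennes,''
\emph{Annales de l'Institut Henri Poincar\'e B}, 21, 225--287.

Le Cam, L. (1986): \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.

Mammen, E. (1987): ``Optimal local Gaussian approximation of an exponential family,''
\emph{Probability Theory and Related Fields}, 76, 103--119.

Nussbaum, M. (1996): ``Asymptotic equivalence of density estimation and Gaussian white noise,''
\emph{Annals of Statistics}, 24, 2399--2430.

Parhi, R., and R.~D. Nowak (2023): ``Near-minimax optimal estimation with shallow ReLU neural
networks,'' \emph{IEEE Transactions on Information Theory}, 69, 1125--1140.

Powers, R.~T., and E. St\o rmer (1970): ``Free states of the canonical anticommutation
relations,'' \emph{Communications in Mathematical Physics}, 16, 1--33.

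Ray, K., and J. Schmidt-Hieber (2018): ``The Le Cam distance between density estimation, Poisson
processes and Gaussian white noise,'' \emph{Mathematical Statistics and Learning}, 1, 101--170.

Rei\ss, M. (2008): ``Asymptotic equivalence for nonparametric regression with multivariate and
random design,'' \emph{Annals of Statistics}, 36, 1957--1982.

Rohde, A. (2004): ``On the asymptotic equivalence and rate of convergence of nonparametric
regression and Gaussian white noise,'' \emph{Statistics and Decisions}, 22, 235--243.

Siegel, J.~W., and J. Xu (2024): ``Sharp bounds on the approximation rates, metric entropy, and
$n$-widths of shallow neural networks,'' \emph{Foundations of Computational Mathematics}, 24,
481--537.

Torgersen, E. (1991): \emph{Comparison of Statistical Experiments}. Cambridge University Press.

Tropp, J.~A. (2012): ``User-friendly tail bounds for sums of random matrices,''
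\emph{Foundations of Computational Mathematics}, 12, 389--434.

Voigtlaender, F. (2022): ``$L^p$ sampling numbers for the Fourier-analytic Barron space,''
arXiv:2208.07605.
\par}

\end{document}
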